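\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{claim*}{Claim}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hY}{\widehat{Y}}

\title{Planar Hop Emulators without Coordinates\\ \Large A Constant-Factor Approximation for Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hop distances of a unit disk graph are approximated, within a constant factor, by those of a planar graph. This follows from the plane hop spanners of Catusse, Chepoi, and Vax\`es (2010) and Biniaz (2019). Davies (2025) and Chang, Conroy, Tan, and Zheng (2025) extended it to all string graphs. Each of these constructions starts from a geometric representation, and such a representation is NP-hard to find from the graph.

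We remove both the representation and the geometric assumption. We give a deterministic polynomial-time algorithm that embeds any connected unweighted graph into a planar graph, with distortion at most a constant times the optimum. Guarantees of this kind were known for embeddings into trees and outerplanar graphs. In particular, constant-distortion planar emulators of unit disk graphs, disk graphs, and string graphs can be computed from the adjacency matrix alone.
\end{abstract}

\section{Introduction}
Many protocols for wireless networks first replace the communication graph by a planar graph. The replacement is useful only if it roughly preserves the number of hops between nodes. When the network is a unit disk graph and the positions of the nodes are known, a plane hop spanner does the job. Often, however, only the links are known, and obstacles may make the network quite different from a unit disk graph. Can a good planar approximation be found from the links alone, whenever one exists?

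Let $G$ be a connected unweighted graph with hop distance $d_G$. A {\em planar emulator} of $G$ with {\em distortion} $\alpha$ is an edge-weighted planar graph $H$ with $V(G)\subseteq V(H)$ such that
\[
d_G(u,v)\leqslant d_H(u,v)\leqslant \alpha\cdot d_G(u,v)\qquad\text{for all }u,v\in V(G).
\]
The {\em planar distortion} $\alpha(G)$ is the infimum of the distortions of all planar emulators of $G$. A plane hop spanner with hop stretch factor $t$ is a planar emulator with distortion $t$. We study the problem of computing an emulator whose distortion is close to $\alpha(G)$.

\subsection{Related Work}
Catusse, Chepoi, and Vax\`es~\cite{CCV} constructed plane hop spanners with stretch factor $449$ for unit disk graphs, and Biniaz~\cite{Biniaz} lowered this to $341$. Davies~\cite{Davies} and, independently, Chang, Conroy, Tan, and Zheng~\cite{CCTZ} proved that $\alpha(G)=O(1)$ for every {\em string graph}, that is, every intersection graph of curves in the plane.

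These algorithms take the points or curves as input. Recognition is NP-hard for unit disk graphs~\cite{BK} and for string graphs~\cite{Kra}, and some string graphs have only exponentially large representations~\cite{KM}. For unit disk graphs one can compute virtual coordinates of quality $O(\log^{2.5}n)$~\cite{PP}. Planarization without positions was studied by Funke and Milosavljevi\'c~\cite{FM} and by Zhang, Jiang, and Chen~\cite{ZJC}.

For arbitrary unweighted graphs, the minimum distortion of an embedding into a tree can be approximated within a constant factor (B\u{a}doiu, Indyk, and Sidiropoulos~\cite{BIS}). Chepoi, Dragan, Newman, Rabinovich, and Vax\`es~\cite{CDNRV} proved the same for outerplanar graphs. We know of no earlier result of this kind for planar graphs. Dhar et al.~\cite{Dhar} study the hardness of testing whether a general finite metric is planar. Graphs of bounded planar distortion are also central in coarse graph theory~\cite{GP}. Georgakopoulos and Molinari~\cite{GM} characterize them by iterated subdivisions and intersection graphs, and ask for an approximation algorithm for the analogous problem on spanning planar subgraphs.

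\subsection{Our Contribution}
We give a deterministic polynomial-time algorithm that computes, for every connected unweighted graph $G$, a planar emulator with distortion $O(\alpha(G))$. The emulator has vertex set $V(G)$ and equal edge weights. Applied to string graphs, the algorithm gives constant distortion without a representation. The emulator need not be a subgraph of $G$, and our constant is very large.

The algorithm first solves a linear system over $\F_2$. It expresses that edges far apart in $G$ cross an even number of times, and it relaxes the Hanani--Tutte criterion for planarity~\cite{Tutte,Schaefer}. The main work is to round a solution to a drawing in which only nearby vertices meet. A solution tells us which of two vertices is to the left of the other, but these answers need not be transitive. We turn them into cyclic orders, one for each component met in a breadth-first sweep, such that consecutive orders agree on distant triples. We then assemble the drawing from these orders. The errors of different levels do not add up. Finally we apply the theorem of~\cite{Davies,CCTZ} to the drawing.

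Sweeping a graph while tracking boundary orders goes back to the planarity test of Lempel, Even, and Cederbaum~\cite{LEC}. Breadth-first layerings also underlie~\cite{CDNRV}. Sorting with inconsistent or imprecise comparisons has been studied in~\cite{ACN,AFHN}.

\section{Preliminaries and Some Ordering Results}
A finite graph is a string graph if and only if it is the intersection graph of connected vertex sets of a plane graph. We call such a family a {\em representation}. The following theorem is the only nonelementary result that we use.

\begin{theorem}[Davies~\cite{Davies}; see also Chang et al.~\cite{CCTZ}]\label{string-thr}
There is a constant $c_0$ such that every connected string graph $S$ has a planar emulator with vertex set $V(S)$, equal edge weights, and distortion $c_0$. It can be computed from a representation of $S$ in time polynomial in the size of the representation.
\end{theorem}

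Fix a connected graph $G$ and an integer $K\geqslant1$, and write $d=d_G$. Two subgraphs or walks are {\em far} from each other if their vertex sets are at distance more than $K$. We regard edge sets as vectors over $\F_2$; in a sum, a walk stands for the edges that it uses an odd number of times. Let $\partial x$ be the set of vertices of odd degree in an edge set $x$. We call $x$ {\em even} if $\partial x=\emptyset$. A {\em $K$-form} is an $\F_2$-valued bilinear form $\beta$ on edge sets such that
\begin{itemize}
\item[(F1)] $\beta(e,e')=0$ for any two edges that are far from each other,
\item[(F2)] $\beta(Z,Z')=0$ for any two even sets, and
\item[(F3)] $\beta(x,y)+\beta(y,x)=|\partial x\cap\partial y|\bmod 2$ for all edge sets $x,y$.
\end{itemize}
It suffices to impose (F2) on a basis of the cycle space and (F3) on single edges. Thus Gaussian elimination finds a $K$-form, or shows that there is none, in polynomial time.

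\begin{lemma}\label{form-lemma}
If $G$ has a planar emulator with distortion $K$, then $G$ has a $K$-form.
\end{lemma}
\begin{proof}
Embed the emulator $H$ in the plane. At each vertex list the incident edges clockwise, starting anywhere. For edges $e\neq e'$ of $H$, let $\beta_H(e,e')$ be the parity of the number of common ends at which $e$ precedes $e'$. Set $\beta_H(e,e)=1$. This form satisfies (F3) and vanishes on vertex-disjoint edges.

To verify (F2), thicken the vertices to disks and the edges to bands. Draw one strand for each edge of $Z$ and one for each edge of $Z'$. At both ends of a common edge put the $Z'$-strand first in clockwise order, so that the two strands cross once in the band. In each disk, pair up the ends of $Z$-strands by chords, and do the same for $Z'$. The number of crossings between the two kinds of chords has the parity of the number of pairs in which a $Z$-end precedes a $Z'$-end. Hence $\beta_H(Z,Z')$ is the parity of the number of crossings between two families of closed curves in the plane, which is zero.

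For each edge $e$ of $G$ let $P_e$ be a shortest path in $H$ between its ends, and define $\beta(e,e')=\beta_H(P_e,P_{e'})$. Since $\partial P_e=\partial e$, properties (F2) and (F3) carry over. The paths have length at most $K$. If $P_e$ and $P_{e'}$ share a vertex, then this vertex is within $K/2$ of an end of each, and so $d(e,e')\leqslant K$. This gives (F1).
\end{proof}

Now fix a $K$-form $\beta$, a root $\rho$, and a breadth-first search tree. The {\em level} of a vertex $v$ is $\ell(v)=d(\rho,v)$, and its {\em stem} $T_v$ is the tree path from $\rho$ to $v$. We picture the root at the bottom. An {\em $r$-component} is a component of the subgraph induced by the vertices of level at least $r$. Define
\[
\sigma(u,v)=\beta(T_u,T_v),\qquad [a,a'\,|\,b,b']=\sigma(a,b)+\sigma(a,b')+\sigma(a',b)+\sigma(a',b').
\]
We use these only for vertices other than $\rho$. By (F3), $\sigma(u,v)+\sigma(v,u)=1$ when $u\neq v$. Hence $[a,a'\,|\,b,b']=[b,b'\,|\,a,a']$ when the two pairs are disjoint.

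\begin{lemma}\label{parity-lemma}
The following statements hold.
\begin{enumerate}
\item If $Z$ is even and some walk from $u$ to $v$ is far from $Z$, then $\beta(Z,T_u)=\beta(Z,T_v)$.
\item Let $Q$ be a walk from $a$ to $a'$ and $Q'$ a walk from $b$ to $b'$. If $Q$ is far from $Q'\cup T_b\cup T_{b'}$ and $Q'$ is far from $T_a\cup T_{a'}$, then $[a,a'\,|\,b,b']=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For statement 1, let $Q$ be the walk. Then $\beta(Z,T_u+Q+T_v)=0$ by (F2), and $\beta(Z,Q)=0$ by (F1). For statement 2, expand $\beta(T_a+Q+T_{a'},\,T_b+Q'+T_{b'})=0$ and use (F1).
\end{proof}

Let $X$ be a set of vertices with a distinguished {\em origin} $o\in X$. For distinct $x,q\in X\setminus\{o\}$ put
\[
c(x,q)=\sigma(x,q)+\sigma(o,x)+\sigma(o,q).
\]
Then $c(x,q)+c(q,x)=1$, and
\begin{equation}\label{twin-eq}
c(x,q)+c(x',q)=[x,x'\,|\,q,o].
\end{equation}
A {\em sorted tree} on $X$ consists of $o$ and a binary tree on $X\setminus\{o\}$ in which a descendant $x$ of $q$ lies in the left subtree of $q$ if and only if $c(x,q)=1$. We write $<$ for the in-order of the tree. If one of $x,q$ is an ancestor of the other, then $x<q$ if and only if $c(x,q)=1$. For other pairs this may fail. We count $o$ as an ancestor of every other element. A new vertex can always be inserted as a leaf, by the usual search.

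The origin followed by the in-order defines a cyclic order on $X$. Two pairs $a,a'$ and $b,b'$ {\em alternate} if the four elements are distinct and $b,b'$ lie on different arcs between $a$ and $a'$.

The next theorem says that well-separated connected sets do not alternate, whatever the shape of the tree. Fix a level $h\geqslant1$ and an $h$-component $\hY$. For $B\subseteq\hY$, define the {\em clearance} of a vertex $v$ of $G$ as
\[
g_B(v)=d(v,B)-\max\{0,\,h-\ell(v)\}.
\]
It changes by at most $2$ along an edge, and it does not decrease when we climb a stem up to level $h$. Set $\kappa=3^8K$.

\begin{theorem}\label{alternate-thr}
Consider a sorted tree on a set $X\subseteq\hY$ whose vertices have level $h$ or $h+1$. Let $A\subseteq V(G)$ and $B\subseteq\hY$ be connected sets with $g_B\geqslant\kappa$ on $A$. Then no pair in $A\cap X$ alternates with a pair in $B\cap X$.
\end{theorem}
\begin{proof}
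Write $g=g_B$. For $s\leqslant\kappa$, let $A_s$ be the component containing $A$ of the subgraph induced by the vertices with $g\geqslant s$.

\begin{claim*}
Let $3K\leqslant s\leqslant\kappa/3$. If $a,a'\in X\cap A_{3s}$ and $b,b'\in X\setminus A_s$, then $[a,a'\,|\,b,b']=0$.
\end{claim*}

To prove the claim, let $Q$ be a path from $a$ to $a'$ in $A_{3s}$. From each of $b,b'$ follow a path in $\hY$ towards $B$ until the distance to $B$ is first less than $s$, and then take a shortest path to $B$. Join the two ends in $B$ to obtain a walk $Q'$. Every vertex of $Q'$ is of one of two types. Either it lies in $\hY$ and is joined to $b$ or $b'$ by a path with $g\geqslant s$, or its distance to $B$ is less than $s$. In both cases it is outside $A_s$.

Every vertex within $K$ of $Q$ lies in $A_{s+1}$. So $Q$ is far from $Q'$. It is also far from $T_b$, for otherwise climbing $T_b$ would lose at most $1$ in clearance and show that $b\in A_s$. The same holds for $T_{b'}$.

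Suppose that $v\in Q'$ is within $K$ of $u\in T_a$. If $v$ is of the first type, then $\ell(u)\geqslant h-K$, and so $d(v,a)\leqslant 2K+1\leqslant3K$. A shortest path from $a$ to $v$ then has $g\geqslant3s-6K\geqslant s$, which contradicts $v\notin A_s$. If $v$ is of the second type, then $d(u,B)<s+K$. Hence $\ell(u)>h-s-K$ and $d(u,a)\leqslant s+K$. This gives $d(a,B)<2s+2K<3s$, which contradicts $a\in A_{3s}$. So $Q'$ is far from $T_a$, and likewise from $T_{a'}$. Lemma~\ref{parity-lemma} now proves the claim.

\medskip
Let the {\em rank} of $x\in X$ be the number of $i\in\{1,\dots,8\}$ with $x\in A_{3^iK}$. Elements of $A$ have rank $8$ and elements of $B$ have rank $0$. By the claim, the bracket of two pairs is zero whenever both ranks in one pair exceed both ranks in the other by at least $2$. This property is unchanged if every rank $i$ is replaced by $8-i$, and we use nothing else. We may therefore assume that $o$ has rank at most $4$.

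Suppose that the theorem fails. Then there are $a<b<a'$ with ranks $8,0,8$. Let $q$ be the lowest common ancestor of $a$ and $a'$. Either $q\in\{a,a'\}$ or $c(a,q)\neq c(a',q)$. In both cases $q$ has rank at least $7$, by~\eqref{twin-eq}. By symmetry assume that $a<b<q$.

Let $p$ be the lowest common ancestor of $a$ and $b$. It lies in the left subtree of $q$. Either $p=a$ or $c(a,p)\neq c(q,p)$, and so $p$ has rank at least $6$. Thus $p<b<q$, and both $p$ and $q$ are ancestors of $b$. This gives $[p,q\,|\,b,o]=c(p,b)+c(q,b)=1$. But $p,q$ have rank at least $6$ and $b,o$ have rank at most $4$, a contradiction.
\end{proof}

We often use the theorem in the following form. Let $Y\subseteq\hY$ be an $r$-component, and let $W$ consist of $Y$ and the parts of the stems of its vertices at level at least $h$. A connected set $A$ is {\em $(z,m)$-confined} if $|\ell(z)-h|\leqslant m$ and every $v\in A$ satisfies $d(v,z)\leqslant m$ or $g_W(v)\geqslant\kappa$.

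\begin{corollary}\label{confined-cor}
Consider a sorted tree as in Theorem~\ref{alternate-thr}. Let $A$ be $(z,m)$-confined, where $\kappa\leqslant m<(r-h)/5$. If $y,y'\in X\cap W$ are at distance more than $10m$ from $z$, then they do not alternate with a pair in $A\cap X$.
\end{corollary}
\begin{proof}
Let $B\subseteq W$ consist of $Y$ and two stem segments that climb from $y$ and $y'$ to $Y$. Then $g_B\geqslant g_W$, so it suffices to check the vertices $v$ with $d(v,z)\leqslant m$. They satisfy $|\ell(v)-h|\leqslant2m$. A vertex of $B$ within $3m$ of $v$ would have level at most $h+5m<r$. It would therefore be within $5m$ of $y$ or $y'$, which would then be within $9m$ of $z$. So $d(v,B)>3m$ and $g_B(v)>m\geqslant\kappa$.
\end{proof}

\section{Planar Emulator Algorithm}
We use the following constant multiples of $K$:
\[
\lambda=2\kappa,\quad \Lambda=20\kappa,\quad M=10\Lambda,\quad \theta=110M,\quad D=20\theta,\quad \mu=30D,\quad C=13000D.
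\]
Let $G_0$ be the input graph. For $K=1,2,\dots$, attach a path with $3D+1$ new vertices to a vertex of $G_0$, call the result $G$, and look for a $K$-form of $G$. Stop at the first success, and take the free end of the path as the root. Let $n=|V(G)|$.

In Section~\ref{order-section} we compute a cyclic order on every $r$-component with $r>D$. In Section~\ref{drawing-section} we use these orders to represent a string graph $S$ on $V(G_0)$ that contains $G_0$ and joins only vertices at distance at most $2C$. The output is the emulator of $S$ from Theorem~\ref{string-thr}, with its weights multiplied by $2C$. The analysis in Section~\ref{analysis-section} then gives our main result.

\begin{theorem}\label{main-thr}
Given a connected unweighted graph $G_0$, one can compute in deterministic polynomial time a planar emulator of $G_0$ with distortion $O(\alpha(G_0))$. The emulator has vertex set $V(G_0)$ and equal edge weights.
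\end{theorem}

\subsection{Computation of the Orders}\label{order-section}
Let $Y$ be an $r$-component with $r>D$. Put $h=r-D$, and let $\hY$ be the $h$-component containing $Y$. The {\em foot} $\phi_r(v)$ of $v\in Y$ is the vertex of $T_v$ at level $h$. We will build a sorted tree $\T_Y$ on all level-$h$ vertices of $\hY$. It defines a cyclic order $\pi_Y$ on $Y$: order the vertices by their feet, and break ties by a fixed order of $V(G)$.

\begin{lemma}\label{order-lemma}
The trees $\T_Y$ can be computed in polynomial time so that the following hold.
\begin{enumerate}
\item[\textup{(P1)}] Let $p,q\in Y$ have feet at distance at most $m$, where $\kappa\leqslant m<D/5$. Then on one of the two arcs of $\pi_Y$ between $p$ and $q$, all vertices have their feet within $10m$ of $\phi_r(p)$.
\item[\textup{(P2)}] Let $Y'\subseteq Y$ be an $(r+1)$-component. Three vertices of $Y'$ whose feet under $\phi_{r+1}$ are pairwise at distance more than $\theta$ have the same cyclic order in $\pi_Y$ and in $\pi_{Y'}$.
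\end{enumerate}
\end{lemma}
\begin{proof}
Property (P1) holds for every sorted tree: apply Corollary~\ref{confined-cor} to a shortest path between the two feet.

For $r=D+1$ there is one component, and its tree has one element. We now construct $\T_{Y'}$ from $\T_Y$. Let $\hY'$ be the $(h+1)$-component containing $Y'$. Let $W$ consist of $Y'$ and the parts of its stems at level at least $h$. Confined sets refer to this $W$. Call the vertices of $\phi_{r+1}(Y')$ the {\em new feet}, and call three new feet {\em spread} if they are pairwise at distance more than $\theta$.

First insert all level-$(h+1)$ vertices of $\hY'$ into $\T_Y$. For a triple as in (P2), replace the old feet by the new feet one at a time. Each old foot is adjacent to its new foot, so by Corollary~\ref{confined-cor} with $m=\kappa$ the cyclic order of the triple does not change. It remains to remove the level-$h$ vertices while keeping the cyclic order of every spread triple. Let $X$ be the current set of elements, and let $q\in X$ have level $h$.

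\medskip\noindent{\bf A replacement for $q$.}
Follow a path in $\hY$ from $q$ towards $W$, up to its first vertex $u$ with $d(u,W)\leqslant\Lambda$. We define a level-$(h+1)$ vertex $q'\in\hY'$, a walk $P$ from $q$ to $q'$, and a vertex $z\in P$.
\begin{itemize}
\item If $\ell(u)>h+\Lambda$, let $q'$ be the successor of the last level-$h$ vertex on the path to $u$. Let $P$ be the part of the path from $q$ to $q'$, and let $z=q$. The rest of the path, and a shortest path from $u$ to $W$, stay above level $h$. So $q'\in\hY'$.
\item Otherwise let $P$ follow the path to $u$, then a shortest path to $W$, and then a stem inside $W$ to a new foot $q'$. Let $z=u$.
\end{itemize}
The {\em tail} of $P$ is its part from $u$ on, and is empty in the first case. It has length at most $3\Lambda$, and its levels lie between $h-\Lambda$ and $h+2\Lambda$. The rest of $P$ lies in $\hY$, at distance more than $\Lambda$ from $W$.

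The even set $Z=T_q+P+T_{q'}$ is thus far from $Y'$. By Lemma~\ref{parity-lemma}, $\beta(Z,T_y)$ has the same value $w$ for all $y\in Y'$. Call $x\in X\setminus\{q\}$ {\em disturbed} if $x=q'$ or $\sigma(q,x)+\sigma(q',x)\neq w$.

\begin{claim*}
Some $(z,M)$-confined set $A$ contains $P$ and all disturbed vertices.
\end{claim*}

The walk $P$ is $(z,M)$-confined. Let $x\neq q'$ be disturbed. We join $x$ to $P$ by a walk whose vertices are within $M$ of $z$ or have $g_W\geqslant\kappa$.

Let $L$ follow a path in $\hY$ from $x$ until it is first within $2\kappa$ of $W$, then a shortest path to $W$, and then a stem up to $Y'$. We have $\sigma(q,x)+\sigma(q',x)=\beta(Z,T_x)+\beta(P,T_x)$. This would equal $w$ if $T_x$ were far from $P$ and $L$ were far from $Z$. So one of the following cases occurs.
\begin{itemize}
\item Some $v\in T_x$ is within $K$ of some $v'\in P$. Descend from $x$ to $v$ and go to $v'$. If $v'$ is outside the tail, this walk has length at most $3K$, and $g_W\geqslant\Lambda-6K\geqslant\kappa$ on it. If $v'$ is in the tail, the walk has length at most $\Lambda+3K$ and stays within $M$ of $z$.
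\item Some $v\in L$ is within $K$ of some $v'\in T_q\cup P\cup T_{q'}$. Follow $L$ to $v$, go to $v'$, and if necessary climb to $q$ or $q'$.

If $d(v,W)>2\kappa$, then the part of $L$ up to $v$ lies in $\hY$ and has $g_W>2\kappa$. The rest of the walk has length at most $3K$, so it has $g_W\geqslant\kappa$.

If $d(v,W)\leqslant2\kappa$, then the part after $v$ has length at most $3\kappa$. It ends within $5\kappa$ of $W$, and hence in the tail. So $d(v,z)\leqslant3\Lambda+3\kappa$ and $\ell(v)\leqslant h+2\Lambda+3\kappa$. The part of $L$ from its first vertex within $2\kappa$ of $W$ to $v$ therefore has length at most $2\Lambda+5\kappa$. Both parts stay within $M$ of $z$, and the earlier vertices of $L$ have $g_W>2\kappa$.
\end{itemize}
This proves the claim.

\medskip\noindent{\bf Updating the tree.}
Call a new foot {\em remote} if its distance from $z$ exceeds $10M$. Remote feet are not in $A$. Suppose that an element $x$ and one of its ancestors both lie in $A$. By Corollary~\ref{confined-cor}, the two subtrees of $x$ cannot both contain a remote foot. To {\em delete} $x$, we discard $x$ and a subtree without remote feet, and put the other subtree in the place of $x$. The tree remains sorted, and the surviving elements keep their order.

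If $q$ has a disturbed ancestor, we delete $q$ and call this ancestor the {\em anchor}.

Otherwise we delete the disturbed descendants of $q$ one by one, write $q'$ in place of $q$, and call this node the anchor. Every ancestor or descendant $x$ of this node now satisfies $\sigma(q',x)=\sigma(q,x)+w$. Each value of $c$ that the tree depends on contains either zero or two such terms, so it is unchanged. This includes the case $q=o$. No second copy of $q'$ is present, since it would lie on the same side of every ancestor as $q$ and hence be a descendant. So the tree remains sorted.

In both cases we then reinsert the missing level-$(h+1)$ vertices of $\hY'$. The number of level-$h$ elements has decreased.

Consider a spread triple $y_1,y_2,y_3$. If all three are remote, they were never removed and their order is unchanged. Otherwise let $d(y_1,z)\leqslant10M$. Then $y_2$ and $y_3$ are more than $100M$ from $z$. The union of $A$ and a shortest path from $z$ to $y_1$ is $(z,10M)$-confined. By Corollary~\ref{confined-cor}, $y_1$ and the anchor lie on the same arc between $y_2$ and $y_3$, both before and after the update. The anchor, $y_2$, and $y_3$ keep their cyclic order, and hence so does the triple.

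After at most $n$ updates we have $\T_{Y'}$. Each update takes polynomial time.
\end{proof}

\subsection{Computation of the Drawing}\label{drawing-section}
We draw $G$ in nested disks. The part that remains to be drawn in a disk is described by an instance.

\subsubsection{Instances and Pictures}
Let $Y$, $r$, $h$, and $\hY$ be as above, and consider vertices of $Y$ of level at most $r+2D$. The {\em leg} of such a vertex is the part of its stem at level at least $h$; it has length at most $3D$.

An ordered pair $(p,q)$ of distinct such vertices is {\em linked at level $j\geqslant h$} if the level-$j$ vertex of one of the two stems is within $\lambda$ of the other stem. A shortest path that witnesses this is a {\em link}. The link and the two stem segments from its ends to the feet form a {\em tie}. The tie is connected and contains both feet. Its levels lie between $h-\lambda$ and $j+\lambda$, and it lies in $\hY$ if $j\geqslant h+\lambda$. We have $d(p,q)\leqslant7D$, and the whole tie is within $7D$ of both $p$ and $q$. The pair is {\em low} if it is linked at some level $j\leqslant r+D$.

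An {\em instance at level $r$} consists of an $r$-component $Y$ and
\begin{itemize}
\item a {\em body} $U\subseteq Y$, which is a union of $(r+2D)$-components,
\item a set of {\em ports} in $Y$, of level at most $r+2D$, which includes all level-$(r+2D)$ vertices of $U$, and
\item a set of {\em wires}, which are linked pairs of ports.
\end{itemize}
The ports are ordered by $\pi_Y$. Ports with the same foot are consecutive, so Theorem~\ref{alternate-thr} also forbids two ports with feet in $A$ from alternating with two ports with feet in $B$.

\begin{lemma}\label{wire-lemma}
If two linked pairs alternate, and one of them is linked at a level at least $h+\lambda$, then all four ports are within $15D$ of each other.
\end{lemma}
\begin{proof}
One of the ties lies in $\hY$; call it $B$. By Theorem~\ref{alternate-thr}, the other tie has a vertex with $g_B<\kappa$. So the ties are within $\kappa+\lambda\leqslant D$ of each other.
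\end{proof}

Consider a plane graph in a disk whose vertices are labeled by vertices of $G$. A set of its vertices is {\em $v$-local} if all its labels are within $C$ of $v$. The graph is a {\em picture} of an instance if the following hold.
\begin{enumerate}
\item For each port $p$ there is a {\em terminal} with label $p$ on the boundary of the disk. The terminals appear in the order of the ports.
\item For each wire $(p,q)$, a $p$-local path joins the terminals of $p$ and $q$.
\item Each $v\in U$ has a nonempty connected $v$-local set $R_v$, which contains the terminal of $v$ if $v$ is a port. If $uv$ is an edge of $U$, then $R_u\cap R_v\neq\emptyset$.
\end{enumerate}

\subsubsection{Construction of a Picture}
We reduce an instance to other instances in four steps. Their pictures are placed in smaller disks and joined to the outer boundary by curves.

A curve that joins an outer and an inner terminal of a port $p$ is a {\em track}. Its {\em owner} is $p$, and so is the owner of a curve drawn for a wire $(p,q)$. Each crossing becomes a vertex, labeled by the owner of one of the two curves. The owners of crossing curves will always be within $400\mu$ of each other. The ends of a wire are within $7D$, and $400\mu+7D\leqslant C$. Therefore the paths and sets of an inner picture stay local when they are prolonged along tracks. This is why the errors do not accumulate.

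\medskip\noindent{\bf Step 1: Cutting along low pairs.}
A low pair of ports $(a,b)$ is {\em proper} if each of the two closed arcs $J_1,J_2$ between $a$ and $b$ contains a port at distance more than $\mu$ from $a$. The pair need not be a wire. While there is a proper pair, we split the instance as follows.

Let $(a,b)$ be proper and linked at level $j\leqslant r+D$. If $j<h+\lambda$, then its feet are within $4\lambda$ of each other. By (P1), all ports on one arc are then within $6D+40\lambda\leqslant\mu$ of $a$, which is impossible. So $j\geqslant h+\lambda$, and the tie $A$ of the pair lies in $\hY$.

Call a port {\em close} if its leg is within $\kappa$ of $A$. Every vertex of $A$ is within $\lambda/2=\kappa$ of $T_a\cup T_b$. Hence every close port other than $a,b$ is linked to $a$ or $b$.

Let $Q$ be a component of $U$. Its ports that are not close all lie on the same arc. Indeed, $Q$ and the legs of two such ports form a connected set at distance more than $\kappa$ from $A$, and Theorem~\ref{alternate-thr} applies. Assign $Q$ to that arc, or to either arc if all its ports are close.

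For $i=1,2$ we form an instance on the same $Y$. Its body consists of the components assigned to $J_i$. Its wires are
\begin{itemize}
\item the wires with both ends in $J_i$,
\item the wires that alternate with $(a,b)$, and
\item for each port $p\in J_i\setminus\{a,b\}$ of a component assigned to the other arc, a linked pair $(p,a)$ or $(p,b)$.
\end{itemize}
Its ports are those of $J_i$, together with the ports outside $J_i$ that its body and wires require. We call the latter {\em foreign}. They are within $15D$ of $a$, by closeness or by Lemma~\ref{wire-lemma}.

Place the two pictures side by side, each facing its arc. The terminals of $a$, $b$, and the foreign ports then face the strip between them. Put one vertex with label $a$, the {\em hub}, in this strip. Join it to all these terminals and to the outer terminals of $a$ and $b$. Join the other terminals to the outer boundary by tracks. No crossings are needed.

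A wire with both ends in $J_i$ is realized in picture $i$, and prolonged by tracks or through the hub. A wire $(p,q)$ that alternates with $(a,b)$ is realized in both pictures. From the outer terminal of $p$ we follow its path in one picture to the foreign terminal of $q$. We pass through the hub to the foreign terminal of $p$ in the other picture, and follow its path there to $q$.

For a port $p\in U$ that is foreign in the picture containing $R_p$, we extend $R_p$ through the hub and along the wire $(p,a)$ or $(p,b)$ of the other picture. The sets of the other ports of $U$ are extended by tracks or through the hub. All labels next to the hub are within $15D$ of $a$, so these paths and sets are local.

\medskip\noindent{\bf Step 2: Drawing the low wires.}
Now there is no proper pair. So every low pair $(p,q)$ is joined by a {\em short arc}, all of whose ports are within $\mu$ of $p$.

Take an annulus along the boundary, with a radial track for each port. Draw each low wire in the sector over its short arc. Two curves cross only if their arcs share a port, so their owners are within $2\mu$. Remove the low wires from the instance. Also remove the ports that belong neither to $U$ nor to a remaining wire.

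Every remaining wire is linked at a level above $r+D$. Whenever the body is empty, here or after Step 3, we draw the wires as straight chords and stop. By Lemma~\ref{wire-lemma}, crossing chords have owners within $15D$.

\medskip\noindent{\bf Step 3: Separating the components of the next level.}
The components of $U$ and the wires are called {\em objects}. Put $t=r+D/2$. The {\em core} of a component is the component together with the legs of its ports down to level $t$. The core of a wire is its link together with its two legs down to level $t$.

A core is connected and lies at level at least $t$. The $(r+1)$-component containing it is the {\em color} of the object and of its ports. A core is at distance at least $D/2$ from every vertex outside its color. In particular, this holds for the cores and stems of objects of other colors.

Two ports of different colors {\em touch} if their legs are within $\kappa$ of each other. This can happen only at level at most $r+\kappa$, so touching ports form a low pair.

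\begin{lemma}\label{touch-lemma}
Let $A$ and $B$ be objects of different colors.
\begin{enumerate}
\item If ports $a,a'$ of $A$ alternate with ports $b,b'$ of $B$, then one of $a,a'$ touches one of $b,b'$.
\item Let $a_1,a_2,a_3$ be distinct ports of $A$, and let each $a_i$ touch a port $b_i$ of $B$. Then for some $i\neq j$, one of the pairs $(a_i,a_j)$ and $(b_i,a_j)$ is low.
\end{enumerate}
\end{lemma}
\begin{proof}
For statement 1, add the legs of $a,a'$ to the core of $A$, and the legs of $b,b'$ to the core of $B$. If no two of these ports touched, the resulting sets would be more than $\kappa$ apart. This contradicts Theorem~\ref{alternate-thr}.

Suppose that statement 2 fails. Let $x_i$ and $y_i$ be the level-$t$ vertices on the legs of $a_i$ and $b_i$. Let $F_i$ descend from $x_i$, cross to the leg of $b_i$ by a path of length at most $\kappa$, and climb to $y_i$. For $j\neq i$, the walk $F_i$ is far from $T_{x_j}$, since otherwise $(a_i,a_j)$ or $(b_i,a_j)$ would be low. In particular $x_i\neq x_j$.

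The even set $Z_i=T_{x_i}+F_i+T_{y_i}$ lies at level at most $r+2\kappa$, because its upper parts cancel. It is therefore far from the core of $A$. By Lemma~\ref{parity-lemma}, $w_i=\beta(Z_i,T_{x_j})$ does not depend on $j$. So for $i\neq j$,
\[
\sigma(x_i,x_j)=w_i+\sigma(y_i,x_j).
\]
Lemma~\ref{parity-lemma}, applied to paths in the two cores, also gives $[y_i,y_j\,|\,x_i,x_j]=0$. Put $\gamma_i=w_i+\sigma(y_i,x_i)$. Then for all $i\neq j$,
\[
1=\sigma(x_i,x_j)+\sigma(x_j,x_i)=w_i+w_j+\sigma(y_i,x_j)+\sigma(y_j,x_i)=\gamma_i+\gamma_j.
\]
Three elements of $\F_2$ cannot be pairwise distinct.
\end{proof}

We now measure lengths along the boundary circle. Starting at any port, divide the ports greedily into maximal runs of diameter at most $2\mu$ in $G$. The arc between consecutive ports within a run gets length $1/n$. The arc from the last port of a run to the next port gets length $1$ if these ports are within $2\mu$ in $G$, and length $100$ otherwise. Let $\delta$ be the resulting distance on the circle.

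A short arc passes at most two ends of runs. Otherwise it would contain a whole run other than the last one, together with the next port, and this run would not be maximal. An arc of length less than $100$ passes fewer than $100$ ends of runs, each of length $1$. Hence for ports $p,q$,
\begin{equation}\label{circle-eq}
(p,q)\text{ is low}\ \Longrightarrow\ \delta(p,q)\leqslant3,
\qquad\qquad
\delta(p,q)<100\ \Longrightarrow\ d(p,q)\leqslant400\mu.
\end{equation}
For the rest of this step, distances refer to $\delta$. A {\em gap} of an object is a closed arc between two of its consecutive ports, or the whole circle if it has only one port.

\begin{lemma}\label{gap-lemma}
If $A$ and $B$ have different colors, then all ports of $B$ are within $12$ of a single gap of $A$.
\end{lemma}
\begin{proof}
Suppose that a port of $B$ touches no port of $A$, and take the gap that contains it. By statement 1 of Lemma~\ref{touch-lemma}, every port of $B$ outside this gap touches one of its ends. Such a port is within $3$ of the gap.

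Now suppose that every port of $B$ touches a port of $A$. By statement 2 of Lemma~\ref{touch-lemma} and~\eqref{circle-eq}, no three ports of $B$ are pairwise more than $9$ apart. If all ports of $B$ are within $9$ of one of them, take the gap containing that port. Otherwise each is within $9$ of one of two ports $b_1,b_2$ with $\delta(b_1,b_2)>9$. By statement 1, on one of the arcs between $b_1$ and $b_2$ every port of $A$ is within $3$ of an end. The gap containing the midpoint of this arc is within $3$ of both $b_1$ and $b_2$.
\end{proof}

\begin{lemma}\label{split-lemma}
Suppose that at least two colors occur. Then the objects can be divided into two nonempty groups, and the circle into two arcs $J_1,J_2$, so that all ports of group $i$ are within $15$ of $J_i$. One arc may be a single point.
\end{lemma}
\begin{proof}
Fix an object $B$ and another color that occurs, which we call red. For each red object $A$, take the gap given by Lemma~\ref{gap-lemma}. Let $I(A)$ be the set of points at distance more than $12$ from this gap. It is empty or an open arc, and it contains no port of $B$.

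If some $I(A)$ is empty, then the ports of $A$ lie on an arc of length at most $24$. Let $J_1$ be the midpoint of this arc, and let group 1 consist of $A$ alone.

Otherwise, for every red $A$, all ports of $A$ and all points outside its chosen gap are within $12$ of $I(A)$. Let $J_1$ be a component of the union of the arcs $I(A)$, and let $J_2$ be its complement. Group 1 consists of the red objects with $I(A)\subseteq J_1$ and the non-red objects that have a port in $J_1$. The other objects, which include $B$, form group 2.

A red object in group 1 has all its ports within $12$ of $J_1$. A red object in group 2 has $I(A)\subseteq J_2$, so its ports are within $12$ of $J_2$. A non-red object in group 2 has all its ports in $J_2$.

Finally, let a non-red object have a port $x\in I(A)\subseteq J_1$ and a port $y$ at distance more than $15$ from $J_1$. Then $x,y$ alternate with the ends of the chosen gap of $A$, and both are more than $3$ from these ends. This contradicts Lemma~\ref{touch-lemma} and~\eqref{circle-eq}.
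\end{proof}

Each group, with its ports, is an instance without proper pairs. Place the picture of group $i$ in a disk facing $J_i$, after widening this arc slightly if it is a point. The track of a port of group $i$ runs along the circle, for length at most $15$, to the nearest point of $J_i$ and then turns inward. This preserves the cyclic order within the group. A port used by both groups gets two tracks. Owners of crossing tracks are within $30$ on the circle, and so within $400\mu$ in $G$ by~\eqref{circle-eq}. We repeat the split until every instance has one color.

\medskip\noindent{\bf Step 4: Moving to the next level.}
Let $Y'$ be the only color. We form an instance at level $r+1$ on $Y'$. Its body consists of the vertices of $U$ above level $r+2D$. We keep all ports and wires, and add the level-$(r+2D+1)$ vertices of $U$ as ports. For every edge $pq$ of $U$ with $\ell(p)=r+2D$ we add the wire $(p,q)$, which is linked at level $r+2D$. The old wires remain linked, since their levels exceed $r+D$.

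We must draw tracks for the old ports across an annulus that has the order $\pi_Y$ outside and $\pi_{Y'}$ inside. Choose a maximal set $N$ of old ports whose feet under $\phi_{r+1}$ are pairwise more than $\theta$ apart. By (P2), the two orders agree on $N$. So the tracks of $N$ can be drawn without crossings.

For every other old port $p$ choose $\nu(p)\in N$ such that their feet under $\phi_{r+1}$ are within $\theta$. Their feet under $\phi_r$ are then within $2\theta$. By (P1) with $m=2\theta$, in each of the two orders there is an arc from $p$ to $\nu(p)$ whose ports are within $6D+20\theta=7D$ of $p$.

The track of $p$ runs along the outer arc, crosses the annulus next to the track of $\nu(p)$, and runs along the inner arc to the terminal of $p$. Two tracks cross only if their outer arcs or their inner arcs share a port. Their owners are then within $14D$.

Prolong the old wires along the tracks. For $p\in U$ of level $r+2D$, let $R_p$ consist of the track of $p$ and the paths of the new wires $(p,q)$. Each such path ends at the inner terminal of $q$, which lies in $R_q$. The other sets $R_v$ are those of the inner picture. This completes the construction.

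\subsection{Distortion and Running Time}\label{analysis-section}
We start at level $r=D+1$. The body is $G_0$, the only port is the vertex at which the path was attached, and there are no wires.

\begin{lemma}\label{time-lemma}
A picture of this instance is computed in polynomial time.
\end{lemma}
\begin{proof}
An instance has at most $n$ ports and $n^2$ wires. Each step takes polynomial time and adds polynomially many vertices. It remains to count the instances.

In Step 1, each side loses a port of the other arc that is more than $\mu$ from $a$. So the splitting has depth at most $n$. Each side contains two ports at distance more than $\mu$. No such pair belongs to both sides, because their common ports are within $15D=\mu/2$ of $a$. Hence Step 1 turns one instance into at most $n^2$ instances. Step 3 partitions the objects, so it turns each of these into at most $n^2+n$ instances.

Only instances with a nonempty body reach Step 4. At a fixed level their bodies are disjoint, so there are at most $n$ of them. There are at most $n$ levels.
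\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thr}]
An emulator of $G_0$ gives an emulator of $G$ with the same distortion, by attaching the same path. By Lemma~\ref{form-lemma}, the search therefore stops with $K\leqslant\alpha(G_0)+1\leqslant2\alpha(G_0)$. A spanning tree shows that $\alpha(G_0)\leqslant|V(G_0)|$, so $n=O(|V(G_0)|)$. By Lemmas~\ref{order-lemma} and~\ref{time-lemma}, we obtain the sets $R_v$, for $v\in V(G_0)$, in polynomial time.

These sets represent a string graph $S$ that contains $G_0$. If $R_u$ and $R_v$ share a vertex, then its label is within $C$ of both $u$ and $v$, and so $d_{G_0}(u,v)\leqslant2C$. Thus $d_S\leqslant d_{G_0}\leqslant2C\,d_S$. Let $H$ be the emulator of $S$ from Theorem~\ref{string-thr}, with its weights multiplied by $2C$. Then
\[
d_{G_0}\leqslant2C\,d_S\leqslant d_H\leqslant2Cc_0\,d_S\leqslant2Cc_0\,d_{G_0}.
\]
The distortion is $2Cc_0=O(K)=O(\alpha(G_0))$.
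\end{proof}

Every connected string graph has planar distortion at most $c_0$. So if the search does not stop with $K\leqslant c_0+1$, the input is not a string graph. Otherwise we forget the equal weights of the emulator and obtain the following.

\begin{corollary}\label{string-cor}
There are a constant $c$ and a polynomial-time algorithm with the following behavior. Given only the adjacency matrix of a connected graph $G_0$, it either reports correctly that $G_0$ is not a string graph, or returns an unweighted planar graph $H$ on $V(G_0)$ with
\[
\frac1c\,d_{G_0}(u,v)\leqslant d_H(u,v)\leqslant c\,d_{G_0}(u,v)\qquad\text{for all }u,v.
\]
In particular, it returns such a graph for every connected unit disk graph and disk graph.
\end{corollary}

\medskip\noindent{\bf Further Questions.}
The edges of $H$ in Corollary~\ref{string-cor} are virtual links, each realized by a path with at most $c$ edges in the network. We do not know whether, for unit disk graphs given without positions, a planar {\em subgraph} with constant hop stretch factor can be found in polynomial time. Our algorithm is also centralized, unlike those of~\cite{CCV,Biniaz}. A localized version for unit disk graphs, and a moderate approximation factor, would both be of interest.

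\end{document}
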